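\documentclass[reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\ii{\mathrm{i}}
\def\one{\mathbf{1}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem*{thmA}{\bf Theorem A}
\newtheorem*{thmB}{\bf Theorem B}
\newtheorem*{thmC}{\bf Theorem C}

\begin{document}

\title[Schauder bases for reduced group C*-algebras]{Schauder bases for reduced C*-algebras of free and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B15, 46L05; Secondary 20F67, 43A30, 46L07}
\keywords{Schauder bases, reduced group C*-algebras, radial multipliers, hyperbolic groups}

\begin{abstract}
We prove that the reduced C*-algebra of a free group has a Schauder basis. More generally, for any finite product of non-elementary hyperbolic groups, we construct an orthonormal system of finitely supported functions which is a basis of the reduced C*-algebra, of the Fourier algebra, and of the noncommutative $L_p$-spaces. The construction rests on the trace class criterion for radial Schur multipliers. We also show that every separable QWEP C*-algebra with the bounded approximation property has a Schauder basis.
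\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. We identify each finitely supported function $x\in\C[G]$ with the operator of left convolution by $x$ on $\ell_2(G)$. We write $\|x\|$ for its operator norm and $\|x\|_2$ for its norm in $\ell_2(G)$, so that $\|x\|_2\leq\|x\|$. The norm closure of $\C[G]$ is the reduced C*-algebra $C^*_\lambda(G)$, and its weak closure is the von Neumann algebra $\mathcal{L}G$. The canonical trace defines the spaces $L_p(\mathcal{L}G)$, and taking Fourier coefficients identifies $L_1(\mathcal{L}G)$ with the Fourier algebra $A(G)$.

A sequence $(\varphi_n)$ in a Banach space is a Schauder basis if every vector has a unique norm convergent expansion $\sum_n c_n\varphi_n$. A space with a basis has the bounded approximation property (BAP): the identity is the pointwise limit of a bounded net of finite rank operators. The converse is false, as Szarek showed \cite{Sza}. For the free groups $\F_n$, the weaker of the two properties has been known since 1979 \cite{Haa}.

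\begin{thm}[Haagerup]
The algebra $C^*_\lambda(\F_n)$ has the BAP, with constant $1$.
\end{thm}

The operators in Haagerup's proof are radial multipliers, and they are not projections. The obvious projections, which truncate a Fourier series to a ball, are not uniformly bounded on $C^*_\lambda(\F_n)$. By Bo\.zejko and Fendler \cite{BozFen}, neither are they uniformly bounded on $L_p(\mathcal{L}\F_n)$ when $|\frac1p-\frac12|>\frac16$; see \cite{GPPW} for recent work on these truncations. Bases of a different nature were found in \cite{JNRX}.

\begin{thm}[Junge--Nielsen--Ruan--Xu]\label{thmJNRX}
Every separable nuclear C*-algebra has a Schauder basis. The same holds for $L_p(\mathcal{L}\F_n)$ when $1<p<\infty$.
\end{thm}

Junge and Ruan \cite{JunRua} extended the second statement to residually finite groups with the approximation property of Haagerup and Kraus. These results leave out $C^*_\lambda(\F_n)$, for which two substitutes for a basis are available. Liu and Ruan \cite{LiuRua} constructed a frame, which gives convergent but redundant expansions. Mei and Vargas-Loaiza \cite{MeiVar} showed that each element is the limit of a subsequence of the partial sums of its Fourier series, for an enumeration of the group depending on the element. To our knowledge, the question of whether $C^*_\lambda(\F_n)$ has a Schauder basis has remained open. We answer it by constructing an analogue of Franklin's orthonormal basis of $C[0,1]$.

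\begin{thmA}
Let $G=G_1\times\cdots\times G_N$, where each $G_k$ is a subgroup of a hyperbolic group and is not virtually cyclic. There is an orthonormal basis of $\ell_2(G)$, consisting of finitely supported functions, which is a Schauder basis of $C^*_\lambda(G)$, of $A(G)$, and of $L_p(\mathcal{L}G)$ for every $1\leq p<\infty$.
\end{thmA}

This covers $\F_n$ for $2\leq n\leq\infty$. Together with Theorem \ref{thmJNRX}, it shows that $C^*_\lambda(G)$ has a basis for every infinite hyperbolic group $G$. No finite dimensional approximation of the group is assumed. This is relevant even for $1<p<\infty$, since a hyperbolic group which is not residually finite has been announced in \cite{OAI}.

Our starting point is the criterion for radial Schur multipliers in terms of Hankel matrices. It is due to Haagerup, Steenstrup and Szwarc \cite{HSS} for trees, and to Mei and de la Salle \cite{MeidlS}, after Ozawa \cite{Oza}, for hyperbolic graphs. We use the version for products \cite[Theorem B]{Ver}. Put $\mathfrak{d}\phi(n)=\phi(n)-\phi(n+1)$.

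\begin{thm}[Vergara]\label{thmVer}
Let $(X,d)$ be a product of $N$ hyperbolic graphs with bounded degree. There is $C>0$ with the following property. If $\phi:\N\to\C$ tends to $0$ and
\begin{align*}
H=\left(\tbinom{N+i-1}{N-1}^{\frac12}\tbinom{N+j-1}{N-1}^{\frac12}\mathfrak{d}^N\phi(i+j)\right)_{i,j\geq0}
\end{align*}
is of trace class, then $\phi\circ d$ is a Schur multiplier on $X$ of norm at most $C\|H\|_{S_1}$.
\end{thm}

In \cite{Ver}, this is applied to weak amenability. We need a finer consequence, namely a bounded partition of unity at dyadic scales. It is the first of the following three conditions on a group $G$ with a length function $|\cdot|$ whose balls $B_r$ are finite.
\begin{itemize}
\item[(M)] For every $\psi\in C_c^\infty(\R)$, the operators of pointwise multiplication by $g\mapsto\psi(|g|/R)$, for $R\geq1$, are uniformly bounded on $C^*_\lambda(G)$.
\item[(RD)] There are $C_0,\alpha>0$ such that $\|x\|\leq C_0(1+r)^\alpha\|x\|_2$ whenever $x$ is supported in $B_r$.
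\item[(K)] There is $\kappa\geq1$ such that, for every finite $F\subset G$ and every $m\geq1$, one can find $a_1,b_1,\dots,a_m,b_m\in G$ for which the sets $a_iFb_i$ are pairwise disjoint and
\begin{align*}
\Big\|\sum_{i=1}^m a_ix_ib_i\Big\|\leq\kappa\max\Big\{\max_i\|x_i\|,\ \Big(\sum_{i=1}^m\|x_i\|_2^2\Big)^{\frac12}\Big\},\quad\forall x_1,\dots,x_m\in\ell_2(F).
\end{align*}
\end{itemize}
Condition (RD) is the property of rapid decay. Condition (K) is modelled on Voiculescu's inequality for sums of free variables \cite{Voi}.

\begin{thmB}
If $G$ satisfies {\rm (M)}, {\rm (RD)} and {\rm (K)}, then the conclusion of Theorem A holds for $G$.
\end{thmB}

The idea is to spread the $j$-th dyadic piece of a function over exponentially many translates, chosen by (K). The more translates are used, the closer the operator norm comes to the $\ell_2$-norm. By (RD), the two norms become comparable after finitely many steps, and at that point a sharp truncation costs nothing. This produces uniformly bounded projections of finite rank, which we then join by steps of rank one. Enlarging an operator to a projection with the help of a remote part of the space is a method of Johnson, Rosenthal and Zippin \cite{JRZ} and Lusky \cite{Lus}. The norms obtained from (K) are relatives of Rosenthal's \cite{Ros}, and our use of the Haar system is inspired by Olevskii's matrices \cite{Ole}.

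We apply (RD) with scalar coefficients only, and we do not obtain a completely bounded basis. We do not know whether $C^*_\lambda(\F_n)$ has one.

Finally, we give a softer argument, which yields neither orthogonality nor a common basis for all $p$, but applies to many other algebras. Recall that a C*-algebra is QWEP if it is a quotient of a C*-algebra with the weak expectation property \cite{Kir}.

\begin{thmC}
A separable infinite dimensional QWEP C*-algebra has a Schauder basis if and only if it has the BAP. Moreover, $C^*_\lambda(G)$ has a Schauder basis for every countably infinite weakly amenable group $G$ such that $\mathcal{L}G$ is QWEP.
\end{thmC}

The algebra $\mathcal{L}G$ is QWEP whenever $G$ is residually finite. Hence this includes, by \cite{GueHig}, the residually finite groups acting properly on finite dimensional CAT(0) cube complexes. The first step of the proof is a variant of Pisier's observation \cite{Pis} that QWEP and an approximation property give factorisations through $\mathcal{B}(\mathcal{H})$ which are bounded, although not completely bounded.

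We construct the projections in Section \ref{sectProj}, and we refine them in Section \ref{sectBasis} to prove Theorem B. In Section \ref{sectHyp} we check the three conditions for products of hyperbolic groups, which gives Theorem A. Section \ref{sectQWEP} contains the proof of Theorem C and is independent of the others.

\section{Bounded projections of finite rank}\label{sectProj}

In this section and the next one, $G$ satisfies (M), (RD) and (K). An operator $T$ on $\ell_2(G)$ is said to be supported in a finite set $F$ if $T=\one_FT\one_F$. We identify such operators with operators on $\ell_2(F)$, and we put
\begin{align*}
\|T\|_\infty=\sup_{\|x\|\leq1}\|Tx\|,\qquad \|T\|_{2\to\infty}=\sup_{\|x\|_2\leq1}\|Tx\|,
\end{align*}
where $x$ ranges over all of $\C[G]$. By a \emph{finite projection} we mean an orthogonal projection of $\ell_2(G)$ supported in some finite set. Our aim is the following result.

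\begin{prop}\label{propProj}
There is $C_1\geq1$ such that, for every finite $E\subset G$, there is a finite projection $P$ whose range contains $\ell_2(E)$, and such that $\|P\|_\infty\leq C_1$.
\end{prop}

\subsection{Weighted copies of a finite set}
Condition (K) will be used only through the next lemma.

\begin{lem}\label{lemCopies}
Let $F\subset G$ be finite. Let $\Omega$ be a finite set with a distinguished point $o$, and let $(m_\omega)_{\omega\in\Omega}$ be positive integers with $m_o=1$. There is an isometry $U:\ell_2(F)\otimes\ell_2(\Omega)\to\ell_2(G)$, with range in $\C[G]$, such that $U(x\otimes\delta_o)=x$ and the following holds. For every contraction $T=(T_{\omega,\omega'})$ on $\ell_2(F)\otimes\ell_2(\Omega)$,
\begin{align}\label{eqCopies}
\|UTU^*\|_\infty\leq\kappa\max\Big\{1,\ \max_{\omega}\sum_{\omega'}c_{\omega,\omega'}\Big\},
\end{align}
where
\begin{align*}
c_{\omega,\omega'}=m_\omega^{-\frac12}\min\left\{m_{\omega'}^{\frac12}\|T_{\omega,\omega'}\|_\infty,\ \|T_{\omega,\omega'}\|_{2\to\infty}\right\}.
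\end{align*}
\end{lem}
\begin{proof}
Apply (K) with $m=\sum_\omega m_\omega$. Replacing $(a_i,b_i)$ by $(a_1^{-1}a_i,b_ib_1^{-1})$, we may assume that $a_1=b_1=e$. Split $\{1,\dots,m\}$ into sets $I_\omega$ of cardinality $m_\omega$, with $I_o=\{1\}$, and define
\begin{align*}
U(x\otimes\delta_\omega)=U_\omega x=m_\omega^{-\frac12}\sum_{i\in I_\omega}a_ixb_i.
\end{align*}
Since the sets $a_iFb_i$ are disjoint, $U$ is an isometry. Moreover,
\begin{align*}
U_\omega^*y=m_\omega^{-\frac12}\sum_{i\in I_\omega}\one_F\cdot(a_i^{-1}yb_i^{-1}).
\end{align*}
Take $y\in\C[G]$ with $\|y\|\leq1$, and put $x_\omega=\sum_{\omega'}T_{\omega,\omega'}U_{\omega'}^*y$. As $T$ is a contraction,
\begin{align}\label{eqL2}
\sum_\omega\|x_\omega\|_2^2\leq\|y\|_2^2\leq1.
\end{align}
Observe that $T_{\omega,\omega'}\one_F=T_{\omega,\omega'}$ and $\|a_i^{-1}yb_i^{-1}\|\leq1$. Hence $\|T_{\omega,\omega'}U_{\omega'}^*y\|\leq m_{\omega'}^{1/2}\|T_{\omega,\omega'}\|_\infty$. The same quantity is at most $\|T_{\omega,\omega'}\|_{2\to\infty}$, because $\|U_{\omega'}^*y\|_2\leq1$. Therefore
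\begin{align}\label{eqLinf}
m_\omega^{-\frac12}\|x_\omega\|\leq\sum_{\omega'}c_{\omega,\omega'}.
\end{align}
Finally,
\begin{align*}
UTU^*y=\sum_\omega\sum_{i\in I_\omega}a_i\big(m_\omega^{-\frac12}x_\omega\big)b_i,
\end{align*}
so \eqref{eqCopies} follows from (K), \eqref{eqL2} and \eqref{eqLinf}.
\end{proof}

\subsection{A dyadic partition with a sharp end}
Fix a smooth function $\theta:\R\to[0,\frac\pi2]$ which is equal to $0$ on $(-\infty,1]$ and to $\frac\pi2$ on $[2,\infty)$. For $R\geq1$ and an integer $J\geq2$, write $\theta_j(g)=\theta(|g|/(2^jR))$ and $F=B_{2^JR}$. Define
\begin{align*}
\chi_0=\cos\theta_0,\qquad \chi_j=\sin\theta_{j-1}\cos\theta_j\quad(0<j<J),\qquad \chi_J=\one_F\sin\theta_{J-1}.
\end{align*}
We regard these functions as multiplication operators on $\ell_2(G)$.

\begin{lem}\label{lemPartition}
There is $M\geq1$, independent of $R$ and $J$, such that:
\begin{itemize}
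\item[(i)] $\sum_{j=0}^J\chi_j^2=\one_F$, and $\chi_0=1$ on $B_R$.
\item[(ii)] $\chi_i\chi_j=0$ whenever $|i-j|\geq2$.
\item[(iii)] The operator $\chi_j$ has norm at most $M$ on $C^*_\lambda(G)$, for all $j<J$.
\end{itemize}
\end{lem}
\begin{proof}
All the functions vanish outside $F$, and only $\chi_0$ is nonzero on $B_R$. If $2^{j-1}R\leq|g|\leq2^jR$ with $1\leq j\leq J$, then $\chi_{j-1}(g)=\cos\theta_{j-1}(g)$, $\chi_j(g)=\sin\theta_{j-1}(g)$, and the other functions vanish at $g$. This gives (i) and (ii).

Let $\psi_0\in C_c^\infty(\R)$ agree with $\cos\theta$ on $[0,\infty)$, and let $\psi_1(r)=\sin\theta(2r)\cos\theta(r)$, which also lies in $C_c^\infty(\R)$. Then $\chi_0(g)=\psi_0(|g|/R)$, and $\chi_j(g)=\psi_1(|g|/(2^jR))$ for $0<j<J$. So (iii) follows from (M).
\end{proof}

\begin{proof}[Proof of Proposition \ref{propProj}]
Fix an integer $L>2^\alpha$. Given $E$, choose $R\geq1$ with $E\subset B_R$, and then $J\geq2$ so large that
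\begin{align}\label{eqCatch}
C_0(1+2^JR)^\alpha\leq L^{J-1}.
\end{align}
Apply Lemma \ref{lemCopies} to $F=B_{2^JR}$, with $\Omega=\{0,\dots,J\}$, $o=0$ and $m_j=L^{2j}$. Put $T_{i,j}=\chi_i\chi_j$. By Lemma \ref{lemPartition}(i), for each $g\in F$, the matrix $(\chi_i(g)\chi_j(g))_{i,j}$ is an orthogonal projection of rank one. Hence $T$ is an orthogonal projection, and $P=UTU^*$ is a finite projection. If $x$ is supported in $B_R$, then $T$ fixes $x\otimes\delta_0$, so $Px=x$.

It remains to estimate the numbers $c_{i,j}$, which vanish unless $|i-j|\leq1$. If $i,j<J$, Lemma \ref{lemPartition}(iii) gives $c_{i,j}\leq LM^2$. Otherwise $i\geq J-1$, and (RD) together with \eqref{eqCatch} gives
\begin{align*}
c_{i,j}\leq L^{-i}\|\chi_i\chi_j\|_{2\to\infty}\leq L^{-(J-1)}C_0(1+2^JR)^\alpha\leq1.
\end{align*}
By \eqref{eqCopies}, we may take $C_1=3\kappa LM^2$.
\end{proof}

\section{From projections to an orthonormal basis}\label{sectBasis}

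We now need to pass from one finite projection to a larger one by adding one vector at a time. We can do so after enlarging the second projection.

\begin{prop}\label{propChain}
Let $\Lambda\geq1$, and let $Q\leq P$ be finite projections with $\|Q\|_\infty,\|P\|_\infty\leq\Lambda$. There are finite projections $Q=S_0\leq S_1\leq\cdots\leq S_r$ such that:
\begin{itemize}
\item[(i)] Each difference $S_l-S_{l-1}$ has rank one.
\item[(ii)] $\|S_l\|_\infty\leq62\kappa\Lambda$ for all $l$.
\item[(iii)] $S_r\geq P$ and $\|S_r\|_\infty\leq\kappa\max\{1,\|P\|_\infty\}$.
\end{itemize}
\end{prop}

The bound in (iii) does not involve $Q$. This is what keeps the constants from growing when the proposition is iterated.

\subsection{Two flags and the Haar system}
Let $J\geq1$ and $n=2^J$. We denote the usual norms on $\C^n$ by $|\cdot|_1$ and $|\cdot|_\infty$, and the projection onto a unit vector $v$ by $vv^*$. Let $(h_\omega)_{\omega\in\Omega}$ be the orthonormal Haar basis of $\C^n$. It consists of the constant vector $h_o$, to which we assign the level $j(o)=0$, and of one vector of mean zero for each dyadic interval of length $2^{J-j}$, $0\leq j<J$, to which we assign the level $j$. In all cases,
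\begin{align}\label{eqHaar}
|h_\omega|_\infty=2^{(j(\omega)-J)/2},\qquad |h_\omega|_1=2^{(J-j(\omega))/2}.
\end{align}
Each point of $\{1,\dots,n\}$ lies in the support of at most two Haar vectors of any given level. Put $m_\omega=2^{\lfloor j(\omega)/2\rfloor}$, so that $m_o=1$ and
\begin{align}\label{eqWeights}
2^{(j(\omega)-1)/4}\leq m_\omega^{\frac12}\leq2^{j(\omega)/4}.
\end{align}
For an operator $p$ on $\C^n$, define
\begin{align*}
\sigma(p)=\max_\omega\sum_{\omega'}|\langle ph_{\omega'},h_\omega\rangle|\Big(\frac{m_{\omega'}}{m_\omega}\Big)^{\frac12}.
\end{align*}

For $0\leq k\leq n$, let $p_k$ be the orthogonal projection onto the vectors supported in $\{1,\dots,k\}$. For $0\leq k<n$, let $q_k$ be the orthogonal projection onto the vectors which are constant on $\{k+1,\dots,n\}$. The first sequence increases from $0$ to $1$, and the second from $h_oh_o^*$ to $1$.

\begin{lem}\label{lemHaar}
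We have $\sigma(p_k)\leq30$ and $\sigma(q_k)\leq60$ for all $k$. Moreover, each of the differences $p_k-p_{k-1}$ and $q_k-q_{k-1}$ is of the form $vv^*$, where $v$ is a unit vector satisfying
\begin{align}\label{eqSpread}
\max_\omega m_\omega^{-\frac12}|\langle v,h_\omega\rangle|\cdot\sum_{\omega'}|\langle v,h_{\omega'}\rangle|\leq30\cdot2^{-J/4}.
\end{align}
\end{lem}
\begin{proof}
We shall use that $2^{5/4}\sum_{j\in\Z}2^{-|j-\gamma|/4}\leq30$ for every $\gamma\in\R$. Fix $k$, and say that $\omega$ is \emph{cut} if the support of $h_\omega$ contains both $k$ and $k+1$. If $\omega$ is not cut, then $p_kh_\omega$ equals $h_\omega$ or $0$. So the row and the column of $\omega$ in the matrix of $p_k$ vanish off the diagonal. In general, \eqref{eqHaar} gives
\begin{align*}
|\langle p_kh_{\omega'},h_\omega\rangle|\leq2^{-|j(\omega)-j(\omega')|/2}.
\end{align*}
At most two indices of each level are cut, so \eqref{eqWeights} yields $\sigma(p_k)\leq30$.

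Next, $q_k=p_k+uu^*$, where $u$ is the normalised indicator function of $\{k+1,\dots,n\}$. Write $n-k=2^{J-\gamma}$. The coefficient $\langle u,h_\omega\rangle$ vanishes unless $\omega=o$ or $\omega$ is cut, which again leaves at most two indices of each level. Furthermore,
\begin{align*}
|\langle u,h_\omega\rangle|\leq\min\{|u|_1|h_\omega|_\infty,\ |u|_\infty|h_\omega|_1\}=2^{-|j(\omega)-\gamma|/2}.
\end{align*}
By \eqref{eqWeights}, $(m_{\omega'}/m_\omega)^{1/2}\leq2^{(1+|j(\omega)-\gamma|+|j(\omega')-\gamma|)/4}$. Thus $\sigma(uu^*)\leq30$, and $\sigma(q_k)\leq60$.

The differences $p_k-p_{k-1}$ and $q_k-q_{k-1}$ are the projections onto
\begin{align*}
v=\delta_k\qquad\text{and}\qquad v=\frac{(n-k)\delta_k-\one_{\{k+1,\dots,n\}}}{\sqrt{(n-k)(n-k+1)}},
\end{align*}
respectively. In both cases $|v|_1\leq2$. By \eqref{eqHaar} and \eqref{eqWeights}, the first factor in \eqref{eqSpread} is at most $2^{5/4}2^{-J/4}$. The second one is at most $4\sum_{j<J}2^{(j-J)/2}\leq10$.
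\end{proof}

\begin{proof}[Proof of Proposition \ref{propChain}]
Let $F$ be a finite set supporting $P$, and hence $Q$. Choose $J\geq1$ with $30|F|^{1/2}\leq2^{J/4}$. Apply Lemma \ref{lemCopies} to the weights $m_\omega$ above, identifying $\ell_2(\Omega)$ with $\C^n$ through $\delta_\omega\mapsto h_\omega$. For operators $T$ on $\ell_2(F)$ and $p$ on $\C^n$, write
\begin{align*}
[T\otimes p]=U(T\otimes p)U^*.
\end{align*}
If $T$ and $p$ are orthogonal projections, then $[T\otimes p]$ is a finite projection, whose rank is the product of their ranks. The first term of the minimum in Lemma \ref{lemCopies} gives
\begin{align}\label{eqTensor}
\|[T\otimes p]\|_\infty\leq\kappa\max\{1,\sigma(p)\|T\|_\infty\}.
\end{align}
On the other hand, $\|T\|_{2\to\infty}\leq|F|^{1/2}$. So, if $v$ satisfies \eqref{eqSpread}, the second term gives
\begin{align}\label{eqRankOne}
\|[T\otimes vv^*]\|_\infty\leq\kappa,
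\end{align}
for \emph{every} orthogonal projection $T$ on $\ell_2(F)$.

Put $D=P-Q$, and choose sequences of orthogonal projections $0=Q_0\leq\cdots\leq Q_a=Q$ and $0=D_0\leq\cdots\leq D_b=D$ with increments of rank one. Start from $Q=[Q\otimes q_0]$, and list the projections
\begin{align*}
[Q\otimes q_{k-1}]+[Q_i\otimes(q_k-q_{k-1})],\qquad1\leq k<n,\quad1\leq i\leq a,
\end{align*}
in the lexicographic order of $(k,i)$. This leads to $[Q\otimes1]$. Continue with
\begin{align*}
[Q\otimes1]+[D\otimes p_{k-1}]+[D_i\otimes(p_k-p_{k-1})],\qquad1\leq k\leq n,\quad1\leq i\leq b,
\end{align*}
in the same order. The resulting sequence satisfies (i), and ends at
\begin{align*}
S_r=[P\otimes1]\geq[P\otimes q_0]=P.
\end{align*}
Since $\sigma(1)=1$, the bound in (iii) follows from \eqref{eqTensor}. Finally, $\|D\|_\infty\leq2\Lambda$, so (ii) follows from \eqref{eqTensor}, \eqref{eqRankOne} and Lemma \ref{lemHaar}.
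\end{proof}

\subsection{Construction of the basis}

\begin{proof}[Proof of Theorem B]
Let $\Lambda=\kappa C_1$ and $Q^{(0)}=0$. Suppose that we have a finite projection $Q^{(k-1)}$ with $\|Q^{(k-1)}\|_\infty\leq\Lambda$. Apply Proposition \ref{propProj} to a finite set which contains $B_k$ and supports $Q^{(k-1)}$. We get $P\geq Q^{(k-1)}$ with $\|P\|_\infty\leq C_1$. Proposition \ref{propChain} joins $Q^{(k-1)}$ to a finite projection $Q^{(k)}\geq P$, and $\|Q^{(k)}\|_\infty\leq\Lambda$ by part (iii).

Concatenating these chains, we obtain an increasing sequence $(S_n)_{n\geq0}$ of finite projections, with $S_0=0$ and increments of rank one, such that
\begin{align*}
\|S_n\|_\infty\leq K:=62\kappa^2C_1,\quad\forall n\geq0.
\end{align*}
Each $x\in\C[G]$ satisfies $S_nx=x$ for all large $n$. Let $\varphi_n$ be a unit vector in the range of $S_n-S_{n-1}$. Then $(\varphi_n)$ is an orthonormal basis of $\ell_2(G)$ contained in $\C[G]$, and $S_nx=\sum_{l\leq n}\langle x,\varphi_l\rangle\varphi_l$.

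By Kaplansky's density theorem and the self-adjointness of $S_n$, the norm of $L_1(\mathcal{L}G)$ satisfies
\begin{align*}
\|S_nx\|_{L_1}=\sup\left\{|\langle x,S_ny\rangle|\ :\ y\in\C[G],\ \|y\|\leq1\right\}\leq K\|x\|_{L_1},\quad\forall x\in\C[G].
\end{align*}
By duality and interpolation, $S_n$ has norm at most $K$ on $L_p(\mathcal{L}G)$ for all $1\leq p\leq\infty$. Since $\C[G]$ is dense in each of the spaces in the statement, $S_nx\to x$ in all of them. The expansions are unique because the functionals $\langle\,\cdot\,,\varphi_l\rangle$ are continuous.
\end{proof}

\section{Products of hyperbolic groups}\label{sectHyp}

We now fix hyperbolic groups $\Gamma_1,\dots,\Gamma_N$, and subgroups $G_k\leq\Gamma_k$ which are not virtually cyclic. We endow $\Gamma=\Gamma_1\times\cdots\times\Gamma_N$ with the sum of the word lengths, and $G=G_1\times\cdots\times G_N$ with the restriction of this length.

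\subsection{Radial multipliers at dyadic scales}

\begin{lem}\label{lemM}
The group $G$ satisfies {\rm (M)}.
\end{lem}
\begin{proof}
The distance $d(g,h)=|gh^{-1}|$ makes $\Gamma$ a product of hyperbolic graphs with bounded degree. The matrix of $x\in\C[G]$ is $(x(gh^{-1}))_{g,h\in G}$, and restricting a Schur multiplier to a subset does not increase its norm. So, for $\phi:\N\to\C$, the norm of multiplication by $\phi(|\cdot|)$ on $C^*_\lambda(G)$ is at most the Schur multiplier norm of $\phi\circ d$.

Take first $\phi(n)=z^n$ with $|z|<1$. The matrix $H$ in Theorem \ref{thmVer} is $(1-z)^N(f_if_j)_{i,j}$, where $f_i=\binom{N+i-1}{N-1}^{1/2}z^i$. It has rank one, and
\begin{align*}
\|H\|_{S_1}=|1-z|^N\sum_{i\geq0}\tbinom{N+i-1}{N-1}|z|^{2i}=\Big(\frac{|1-z|}{1-|z|^2}\Big)^N.
\end{align*}
For $z_t=e^{(-1+\ii t)/R}$, with $t\in\R$ and $R\geq1$, we have $|1-z_t|\leq(1+|t|)/R$ and $1-|z_t|^2\geq1/(2R)$. Thus $\|H\|_{S_1}\leq2^N(1+|t|)^N$.

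Now let $\psi\in C_c^\infty(\R)$. There is a Schwartz function $\mu$ such that $e^r\psi(r)=\int_\R\mu(t)e^{\ii tr}\,dt$. Then $\psi(n/R)=\int_\R\mu(t)z_t^n\,dt$. By Theorem \ref{thmVer}, multiplication by $\psi(|\cdot|/R)$ has norm at most
\begin{align*}
2^NC\int_\R|\mu(t)|(1+|t|)^N\,dt,
\end{align*}
which does not depend on $R$.
\end{proof}

\subsection{Translates in free position}
For (K), we adapt the averaging argument of Powers \cite{Pow}, in the geometric form given to it by de la Harpe \cite{Har1}. We need the following standard facts about a hyperbolic group; see \cite[\S 8.2]{Gro} and \cite[Chapter 8]{GhyHar}. Its torsion subgroups are finite. An element of infinite order has exactly two fixed points on the boundary, and its powers act properly discontinuously on their complement. If a subgroup $G_0$ is not virtually cyclic, its limit set $\partial G_0$ is compact, $G_0$-invariant and uncountable, and the pairs of fixed points of elements of infinite order in $G_0$ are dense in $\partial G_0\times\partial G_0$.

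\begin{lem}\label{lemPowers}
Let $G_0$ be a subgroup of a hyperbolic group, and assume that it is not virtually cyclic. There is $\nu\geq1$ with the following property. For every nonempty finite $F\subset G_0$, there are $s,t\in G_0$ and a partition $G_0=X\sqcup Y$ such that:
\begin{itemize}
\item[(i)] $fX\subset Y$ for all $f\in sF$.
\item[(ii)] The sets $t^iY$, $i\in\Z$, are pairwise disjoint.
\item[(iii)] Each element of $G_0$ lies in $fX$ for at most $\nu$ elements $f\in sF$, and in $f^{-1}X$ for at most $\nu$ elements $f\in sF$.
\item[(iv)] The sets $t^isFt^{-i}$, $i\in\Z$, are pairwise disjoint.
\end{itemize}
\end{lem}
\begin{proof}
Only countably many points of $\partial G_0$ are fixed by an element of infinite order. So there is $\xi\in\partial G_0$ whose stabiliser in $G_0$ is a torsion group, hence finite. Let $\nu$ be its order.

Given $F$, choose $s$ so that no element of $sF$ fixes $\xi$. Then choose an open neighbourhood $V$ of $\xi$ in $\partial G_0$ such that $fV\cap f'V=\varnothing$ whenever $f,f'\in\{e\}\cup sF\cup(sF)^{-1}$ and $f\xi\neq f'\xi$. Put
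\begin{align*}
X=\{g\in G_0\ :\ g\xi\in V\},\qquad Y=G_0\setminus X.
\end{align*}
Since $fX=\{g\,:\,g\xi\in fV\}$, we get (i) and (iii). Take $t\in G_0$ of infinite order with both fixed points in $V$. After replacing $t$ by a power, the translates of the compact set $\partial G_0\setminus V$ under $\langle t\rangle$ are pairwise disjoint. This gives (ii).

By (i), each element of $t^isFt^{-i}$ maps the complement of $t^iY$ into $t^iY$. Observe that $Y\neq\varnothing$, because $e\in X$. If $g$ belonged to $t^isFt^{-i}$ and to $t^jsFt^{-j}$ with $i\neq j$, it would map $t^lY$ into $t^iY\cap t^jY=\varnothing$ for any $l\neq i,j$. This proves (iv).
\end{proof}

\begin{lem}\label{lemK}
The group $G$ satisfies {\rm (K)}.
\end{lem}
\begin{proof}
We may assume that $F=F_1\times\cdots\times F_N$ with each $F_k$ nonempty. Let $\nu_k,s_k,t_k,X_k,Y_k$ be given by Lemma \ref{lemPowers} for $F_k\subset G_k$. Put $\nu=\nu_1\cdots\nu_N$, $s=(s_k)$, $t=(t_k)$, and
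\begin{align*}
a_i=t^is,\qquad b_i=t^{-i},\qquad1\leq i\leq m.
\end{align*}
The sets $a_iFb_i$ are disjoint by (iv). Take $x_1,\dots,x_m\in\ell_2(F)$, and put $y_i=sx_i$. For $I\subset\{1,\dots,N\}$, let $e_I$ be the projection of $\ell_2(G)$ onto the functions supported in
\begin{align*}
\{g\in G\ :\ g_k\in Y_k\text{ for }k\in I,\ \ g_k\in X_k\text{ for }k\notin I\}.
\end{align*}
These projections add up to $1$. Hence, as operators on $\ell_2(G)$,
\begin{align*}
\sum_ia_ix_ib_i=\sum_{I,I'}Z_{I,I'},\qquad\text{where}\quad Z_{I,I'}=\sum_it^ie_Iy_ie_{I'}t^{-i}.
\end{align*}
By (i), $Z_{I,I'}=0$ unless $I\cup I'=\{1,\dots,N\}$, which leaves $3^N$ terms. By (ii), for each nonempty $I$, the projections $t^ie_It^{-i}$ are pairwise orthogonal. So, if both $I$ and $I'$ are nonempty, $\|Z_{I,I'}\|\leq\max_i\|x_i\|$.

Suppose now that $I'=\varnothing$, and so $I\neq\varnothing$. The summands of $Z_{I,\varnothing}$ have orthogonal ranges, which gives $\|Z_{I,\varnothing}\|^2\leq\sum_i\|y_ie_\varnothing\|^2$. If $\zeta$ is in the range of $e_\varnothing$, then by (iii) the sum $(y_i\zeta)(g)=\sum_fy_i(f)\zeta(f^{-1}g)$ has at most $\nu$ nonzero terms. By the Cauchy--Schwarz inequality,
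\begin{align*}
\|y_i\zeta\|_2^2\leq\nu\sum_{g,f}|y_i(f)|^2|\zeta(f^{-1}g)|^2=\nu\|x_i\|_2^2\|\zeta\|_2^2.
\end{align*}
Therefore $\|Z_{I,\varnothing}\|^2\leq\nu\sum_i\|x_i\|_2^2$. The case $I=\varnothing$ follows by taking adjoints and using the second half of (iii). We conclude that (K) holds with $\kappa=3^N\nu^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Hyperbolic groups satisfy (RD) \cite{Har2,Jol}. This property passes to finite direct products, and to subgroups with the restricted length \cite{Jol}. Conditions (M) and (K) are given by Lemmas \ref{lemM} and \ref{lemK}, so Theorem B applies.
\end{proof}

\section{Bases of QWEP C*-algebras}\label{sectQWEP}

Both parts of Theorem C are consequences of the following statement.

\begin{prop}\label{propQWEP}
Let $A$ be a separable infinite dimensional C*-subalgebra of a QWEP C*-algebra $B$. Assume that there is a net of finite rank operators $B\to A$, of norm at most $\lambda$, which converges to the identity pointwise on $A$. Then $A$ has a Schauder basis.
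\end{prop}

We keep these hypotheses throughout the section.

\begin{lem}\label{lemFactor}
For every finite dimensional subspace $E\subset A$, there are a power of two $k$ and operators $u:A\to M_k(\C)$, $v:M_k(\C)\to A$, of norm at most $2\lambda$, such that $vu$ is the identity on $E$.
\end{lem}
\begin{proof}
Let $E_1,E_2$ be finite dimensional normed spaces. For a Banach space $X$, let $\Phi(X)$ be the closure of the set of products $\beta\gamma$, where $\gamma:E_1\to X$ and $\beta:X\to E_2$ are contractions. We claim that $\Phi(X^{**})=\Phi(X)$. The inclusion $\Phi(X)\subset\Phi(X^{**})$ is clear. For the other one, we use local reflexivity in the following form \cite{Dea}: a contraction from a finite dimensional space into $Z^{**}$ is a pointwise weak* limit of contractions into $Z$. Applied to $\beta^*:E_2^*\to X^{***}$, it allows us to assume that $\beta$ is weak* continuous. Applied then to $\gamma$, it proves the claim.

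Write $B$ as a quotient of a C*-algebra $W\subset\mathcal{B}(\mathcal{H})$ with the weak expectation property. The normal extension of the weak expectation is a contractive projection of $\mathcal{B}(\mathcal{H})^{**}$ onto $W^{**}$, and $B^{**}$ is a direct summand of $W^{**}$. Since $\mathcal{B}(\mathcal{H})$ is the bidual of the compact operators $\mathcal{K}(\mathcal{H})$, we get
\begin{align*}
\Phi(B)=\Phi(B^{**})\subset\Phi(\mathcal{B}(\mathcal{H})^{**})=\Phi(\mathcal{K}(\mathcal{H})).
\end{align*}
Compressing to finite corners, we see that each element of $\Phi(B)$ is a limit of products of contractions through matrix algebras. Their sizes can be taken to be powers of two.

Now fix a bounded projection $\pi$ of $A$ onto $E$. Choose $S$ in the given net which is close to the identity on $E$, and then $S'$ which is close to the identity on $E_1=S(A)$. Apply the previous paragraph to the inclusion $E_1\subset B$ and to $\lambda^{-1}S':B\to E_2=S'(B)$. We obtain a contraction $u_0:E_1\to M_k(\C)$, and $v_0:M_k(\C)\to A$ of norm at most $\lambda$, such that $u=u_0S|_A$ satisfies $\|(v_0u-1)\pi\|\leq\frac12$. The operator $1+(v_0u-1)\pi$ agrees with $v_0u$ on $E$, and has an inverse of norm at most $2$. So we may take $v=(1+(v_0u-1)\pi)^{-1}v_0$.
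\end{proof}

The next step follows the pattern of \cite{JRZ,Lus,JNRX}.

\begin{lem}\label{lemSum}
There are powers of two $k_n$ such that $A\oplus Z$ has a Schauder basis, where $Z$ is the $c_0$-sum of the algebras $M_{k_n}(\C)$.
\end{lem}
\begin{proof}
Choose inductively finite dimensional subspaces $E_1\subset E_2\subset\cdots$ with dense union, and maps $u_n,v_n$ given by Lemma \ref{lemFactor} for $E_n$, so that $E_{n+1}$ contains the range of $v_n$. Then $v_mu_mv_n=v_n$ for $m>n$. The space $A\oplus Z$ is isomorphic to
\begin{align*}
\mathcal{Y}=\Big\{(a;z_1,z_2,\dots)\in A\times\prod_nM_{k_n}(\C)\ :\ \|z_n-u_na\|\to0\Big\},
\end{align*}
endowed with the supremum norm. Define
\begin{align*}
\Pi_n(a;z_1,z_2,\dots)=(v_nz_n;z_1,\dots,z_n,u_{n+1}v_nz_n,u_{n+2}v_nz_n,\dots),
\end{align*}
and $\Pi_0=0$. Then $\|\Pi_n\|\leq4\lambda^2$ and $\Pi_n\Pi_m=\Pi_{\min\{n,m\}}$. If $a\in E_n$ and $z_j=u_ja$ for all $j\geq n$, then $\Pi_n$ fixes $(a;z_1,z_2,\dots)$. Such vectors are dense in $\mathcal{Y}$, so $\Pi_n$ converges pointwise to the identity.

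The range of $\Pi_n-\Pi_{n-1}$ consists of the vectors in the range of $\Pi_n$ with $z_1=\dots=z_{n-1}=0$. The coordinate $z_n$ identifies it with $M_{k_n}(\C)$, with distortion at most $4\lambda^2$. Order the matrix units $e_{ij}$ by the value of $\max\{i,j\}$, listing each new column before each new row. Every partial sum projection is then a sum of at most three rectangular compressions, so it has norm at most $3$. Concatenating these bases, we obtain a basis of $\mathcal{Y}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propQWEP}]
If $A$ is of type I, it is nuclear and Theorem \ref{thmJNRX} applies. Assume that it is not, and let $\mathcal{C}=\bigotimes_{n\geq1}M_2(\C)$. Glimm's theorem \cite[Theorem 6.7.3]{Ped}, applied to an antiliminary quotient of $A$, gives a contraction $A\to\mathcal{C}$ which restricts to a surjective $\ast$-homomorphism on some C*-subalgebra of $A$. This homomorphism has a contractive linear section, by the Choi--Effros theorem \cite{ChoEff}. Hence $A$ contains a complemented copy of $\mathcal{C}$.

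Let $(r_n)$ take every value in $\{0,1,2,\dots\}$ infinitely often, and let $Z_0$ be the $c_0$-sum of the algebras $M_{2^{r_n}}(\C)$. It embeds isometrically in $\mathcal{C}$ by
\begin{align*}
\iota(z)=\sum_{n\geq1}e_{11}^{\otimes(n-1)}\otimes e_{22}\otimes z_n\otimes1\otimes\cdots.
\end{align*}
Let $\tau_i$ be the state of $M_2(\C)$ given by the $(i,i)$ entry, and put
\begin{align*}
\tau=\tau_1^{\otimes\infty},\qquad\rho_n=\tau_1^{\otimes(n-1)}\otimes\tau_2\otimes\mathrm{id}^{\otimes r_n}\otimes\tau_1^{\otimes\infty}.
\end{align*}
If $x$ lies in a finite tensor product, then $\rho_n(x)=\tau(x)1$ for all large $n$. So $x\mapsto(\rho_n(x)-\tau(x)1)_n$ is a bounded map from $\mathcal{C}$ to $Z_0$. It is a left inverse of $\iota$, because $\rho_n(\iota(z))=z_n$ and $\tau(\iota(z))=0$.

Thus $A\cong A_0\oplus Z_0$ for some Banach space $A_0$. For $Z$ as in Lemma \ref{lemSum}, we have $Z_0\oplus Z\cong Z_0$. Therefore $A\cong A\oplus Z$, which has a basis.
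\end{proof}

\begin{proof}[Proof of Theorem C]
A space with a basis has the BAP. For the converse, apply Proposition \ref{propQWEP} with $B=A$. For the second statement, take $A=C^*_\lambda(G)$ and $B=\mathcal{L}G$. Weak amenability provides finitely supported multipliers which converge pointwise to $1$ and are uniformly bounded on $\mathcal{L}G$, and these form the required net.
\end{proof}

\end{document}
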